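\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\TT{\mathbb{T}}
\def\ZZ{\mathbb{Z}}
\def\NN{\mathcal{N}}
\def\ep{\epsilon}
\def\var{\operatorname{Var}}

\begin{document}

\title{Coexistence in the $q$-voter model for every $q<1$\\ in three or more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A site in the $q$-voter model switches opinion at rate $f^q$ when a proportion $f$ of its neighbors disagree with it. The two opinions are expected to coexist whenever $q<1$, but on a given lattice the existing proofs work only near the ends of this range. We prove coexistence and complete convergence for every $0<q<1$, every $d\ge 3$, and every finite symmetric neighborhood. This settles a conjecture of Cox and Perkins in all dimensions except two. On a torus with $n$ points the density stays near 1/2 for time $e^{cn}$, which is the correct order. The key is a nonperturbative survival criterion: under a concavity assumption, a type survives if its mean-field growth rate is positive at the density given by the return probability of the random walk. The criterion also lowers the upper bound on the critical value of the contact process on $\ZZ^3$ from 0.339 to 0.253.
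\end{abstract}

\section{Introduction}

A voter model assigns an opinion $\xi_t(x)\in\{0,1\}$ to each $x\in\ZZ^d$. The neighbors of $x$ are the points of $x+\NN$, and $f_x$ is the proportion of them that disagree with $x$. Throughout, $\NN$ is a finite set with $k$ points that generates $\ZZ^d$, does not contain 0, and satisfies $\NN=-\NN$. In the $q$-voter model, $x$ switches at rate $f_x^q$. The system was used by Abrams and Strogatz \cite{AS} to describe competing languages and has a large physics literature, see \cite{CMPS} and the references in \cite{ASD}.

It will be useful to consider more general rates, in which a voter with opinion $i$ switches at rate $g_i(f_x)$. On the complete graph the density of 1's then obeys the mean-field equation
\begin{equation}\label{mf}
du/dt=\phi(u)=(1-u)g_0(u)-u\,g_1(1-u).
\end{equation}
For the $q$-voter model with $q<1$, $\phi$ is positive on $(0,1/2)$ and negative on $(1/2,1)$, so coexistence is predicted. The prediction has been confirmed in the following cases.

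\begin{itemize}
\item The case $q=0$ is the threshold voter model of Cox and Durrett \cite{CD}. Liggett \cite{L94} proved coexistence, apart from the nearest neighbor case in $d=1$, and Handjani \cite{H} proved complete convergence. The method is to raise the rate of $1\to0$ flips to 1 and compare with a contact process. For a given neighborhood this loses too much when $q$ is near 1.

\item Agarwal, Simper, and Durrett \cite{ASD} considered the three-dimensional torus with $n$ points and $1-q\sim Cn^{-a}$, $2/3<a<1$. Using the theory of voter model perturbations \cite{CDP}, they showed that the density remains near 1/2 for any polynomial amount of time.

\item Cox and Perkins \cite{CP23}, building on \cite{CP14}, proved complete convergence with coexistence when $2\le d\le4$, $k\le 8$, and $q$ is sufficiently close to 1.
\end{itemize}

No monotonicity in $q$ is known, so these results do not determine what happens in between. Conjecture 1.5 of \cite{CP23} asserts complete convergence with coexistence for all $0<q<1$, all $d\ge2$, and all neighborhoods, and its authors point out that even a single pair $(d,\NN)$ would be of great interest. We will prove the conjecture for all $d\ge3$.

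\subsection{Complete convergence}

Let ${\bf 0}$ and ${\bf 1}$ be the constant configurations, and let $\beta_0$ and $\beta_1$ be the probabilities that they are reached in finite time.

\begin{theorem}\label{cct}
Suppose $d\ge3$ and $0<q<1$. The $q$-voter model has a stationary distribution $\nu$, under which both opinions occur at infinitely many sites, such that for every initial configuration
$$
\xi_t\Rightarrow\beta_0\delta_{\bf 0}+\beta_1\delta_{\bf 1}+(1-\beta_0-\beta_1)\nu\qquad\hbox{as $t\to\infty$.}
$$
The measure $\nu$ is invariant and mixing under translations, and is unchanged when the opinions are interchanged. Unless $\xi_0$ is constant, $\beta_0+\beta_1<1$.
\end{theorem}

\subsection{Exponential persistence on the torus}

Let $\TT_n=(\ZZ/L\ZZ)^d$ with $n=L^d$, and let $U_n(t)$ be the fraction of sites of $\TT_n$ that have opinion 1 at time $t$.

\begin{theorem}\label{torus}
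Suppose $d\ge3$ and $0<q<1$, and start from product measure with density $u_0\in(0,1)$. For each $\gamma>0$ there are $T_0,c,C\in(0,\infty)$ so that if $n$ is large, then with probability at least $1-e^{-cn}$,
$$
|U_n(t)-1/2|\le\gamma\quad\hbox{for all $t\in[T_0,e^{cn}]$},
$$
and consensus is reached by time $e^{Cn}$.
\end{theorem}

This is the exponential lifetime predicted in the physics literature, as reported in the introduction of \cite{ASD}. The shorter lifetimes discussed later in that paper concern $q$ tending to 1 with $n$.

\subsection{A mean-field test for survival}

Let $\rho$ be the probability that the discrete time random walk with steps uniform on $\NN$ ever returns to its starting point. In the linear voter model at very low density, $\rho$ is the equilibrium probability that a neighbor of a 1 is also a 1. So a rare type experiences a local density $\rho$ rather than 0. Our main tool says that it is enough to check the sign of \eqref{mf} at this density. From now on we identify a configuration with its set of 1's.

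\begin{theorem}\label{test}
Suppose $d\ge3$. Assume that
\begin{itemize}
\item[(i)] $g_0(0)=0$, $g_0>0$ on $(0,1]$, and $f/g_0(f)$ is concave and nondecreasing on $(0,1]$;
\item[(ii)] $g_1$ is nonnegative, concave, and nondecreasing on $[0,1]$, and is not identically 0.
\end{itemize}
If $\phi(\rho)>0$, then there is a $C<\infty$ so that, starting from any finite $S\neq\emptyset$,
$$
\P(\xi_t\neq\emptyset\hbox{ for all }t)\ge (1+C|S|^{-1/3})^{-1}.
$$
\end{theorem}

The $q$-voter model with $0<q<1$ satisfies (i) and (ii), and $\phi(\rho)>0$ exactly when $\rho<1/2$. This condition does not involve $q$, and it always holds.

\begin{theorem}\label{return}
If $d\ge3$, then $\rho<1/2$ for every neighborhood $\NN$.
\end{theorem}

Theorem \ref{test} also applies to the contact process with infection rate $\lambda$ per neighbor, for which $g_0(f)=k\lambda f$ and $g_1\equiv1$.

\begin{corollary}
In $d\ge3$ the critical value of the contact process satisfies $\lambda_c\le 1/(k(1-\rho))$.
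\end{corollary}

For nearest neighbors, the best earlier bound that we know is due to Xue \cite{X} and is larger by a factor $1+\rho$. On $\ZZ^3$, where $\rho=0.3405\ldots$, his bound is $0.339$ and ours is $0.253$.

\medskip\noindent
{\bf Outline of the proofs.}

\begin{itemize}
\item Section \ref{sec:grep} gives two constructions of the $q$-voter model. The second shows that it has an annihilating dual for every $q<1$ and every $\NN$, a property conjectured in \cite{CP23}.

\item Section \ref{sec:surv} contains the main idea. We put weights on the 1's in such a way that they solve the heat equation with a martingale noise, even though the flip rates are nonlinear. The noise is bounded by a quadratic form in the weights. One unit of noise then produces at most $\theta$ further units, and $\theta<1$ exactly when $\phi(\rho)>0$. Proving survival with an $L^2$ bounded martingale goes back to the linear systems of Holley and Liggett \cite{HL} and Griffeath \cite{G83}, see Chapter IX of \cite{L85} and \cite{X}. Our weights are not a linear system, since their jumps depend on the configuration, and their second moments satisfy no closed equation.

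\item In Section \ref{sec:cct} we combine a local version of this estimate with duality to prove Theorem \ref{cct}. The parity argument used there comes from Bramson, Ding, and Durrett \cite{BDD}, see also \cite{H,SS,CP14}.

\item In Section \ref{sec:torus} the same estimate starts a block construction, which gives Theorem \ref{torus}.

\item Section \ref{sec:return}, which is independent of the others, proves Theorem \ref{return}.
\end{itemize}

\subsection{Two dimensions, and $q>1$}

Theorem 1.9 of \cite{CP23} gives complete convergence with coexistence for sufficiently small finite range voter model perturbations on $\ZZ^2$ that are monotone, are cancellative, and have a positive drift parameter $\Theta_3$. For the $q$-voter model, with any $\NN$ whose covariance matrix is a multiple of the identity, Cox and Perkins verify all of these hypotheses except the cancellative one. Lemma \ref{canc} below supplies it. Thus their restriction $k\le8$ can be dropped in $d=2$ as well, which together with Theorem \ref{cct} proves their Conjecture 1.4.

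Our method needs transience, and we do not settle the case of $d=2$ with general $q<1$. We also prove nothing about the clustering that is expected for fixed $q>1$.

\section{Two constructions, duality}\label{sec:grep}

In this section $0<q<1$. Everything applies on both $\ZZ^d$ and $\TT_n$.

\subsection{Monotone construction}\label{ss:mono}

For each site $x$ and each $i\in\{0,1\}$, take a rate 1 Poisson process whose arrivals carry independent uniform marks on $(0,1)$. At an arrival, $x$ switches if it has opinion $i$ and the mark is less than $f_x^q$. This construction preserves inclusion between configurations.

For $S\subset\Lambda$ with $\Lambda$ finite, let $\xi^{S,\Lambda}_t$ be the \emph{truncated process}, which starts from $S$ and has all sites outside $\Lambda$ frozen at 0. It uses only the arrivals in $\Lambda$, and
\begin{equation}\label{mono}
\xi^{S,\Lambda}_t\subset\xi_t\quad\hbox{for all $t$, whenever $S\subset\xi_0$.}
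\end{equation}

\subsection{Annihilating dual}\label{ss:dual}

\begin{lemma}\label{canc}
There is a random set $H\subset\NN$, equal to each subset of $\NN$ with positive probability, so that
$$
(|F|/k)^q=2^{1-q}\,\P(|H\cap F|\hbox{ is odd})\quad\hbox{for all $F\subset\NN$.}
$$
\end{lemma}

\begin{proof}
For $|s|\le1$ we have $1-(1-s)^q=\sum_{j\ge1}w_js^j$, where the coefficients $w_j=q(1-q)\cdots(j-1-q)/j!$ are positive and sum to 1. Pick $J$ with $\P(J=j)=w_j$, sample $J$ points from $\NN$ with replacement, and let $H$ consist of the points sampled an odd number of times. The parity of $|H\cap F|$ is that of the number of samples in $F$. Writing $f=|F|/k$,
$$
\P(|H\cap F|\hbox{ is odd})=\sum_{j\ge1}w_j\,\frac{1-(1-2f)^j}{2}=\frac{(2f)^q}{2}.\qedhere
$$
\end{proof}

This gives a second construction. At rate $2^{1-q}$ each site $x$ is \emph{updated}: it draws a copy of $H$, and switches if an odd number of sites in $x+H$ disagree with it. When $|H|=1$, it simply copies a neighbor.

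Let $\sigma_t=2\xi_t-1$. Put $H^*=H$ if $|H|$ is odd, and $H^*=H\cup\{0\}$ otherwise. An update replaces $\sigma(x)$ by $\prod_{y\in x+H^*}\sigma(y)$, so the process is cancellative in the sense of Griffeath \cite{G79}. Let $\zeta^A_t$ be the chain on finite sets that starts at $A$ and in which each $x\in\zeta$, at rate $2^{1-q}$, causes the transition
$$
\zeta\to(\zeta\setminus\{x\})\,\triangle\,(x+H^*).
$$
It preserves the parity of $|\zeta|$ and is dominated by a branching random walk, so $\E|\zeta_t^{\{x\}}|\le e^{2kt}$. Reading the updates backwards in time gives, for the process started from $\xi$,
\begin{equation}\label{dual}
\psi^\xi_t(A):=\E_\xi\prod_{x\in A}\sigma_t(x)=\E\prod_{x\in\zeta^A_t}\sigma_0(x).
\end{equation}

\section{Survival}\label{sec:surv}

Until Section \ref{ss:local}, $g_0$ and $g_1$ are any rates that satisfy the hypotheses of Theorem \ref{test}. Define $D,\theta>0$ by
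\begin{equation}\label{Dtheta}
D^2=\frac{g_0(\rho)\,g_1(1-\rho)}{\rho(1-\rho)},\qquad
\theta^2=\frac{\rho\, g_1(1-\rho)}{(1-\rho)\,g_0(\rho)}.
\end{equation}
The assumption $\phi(\rho)>0$ says that $\theta<1$.

Fix a finite $\Lambda\subset\ZZ^d$ and a nonempty $S\subset\Lambda$. Constants in this section depend only on $\NN$ and the rates. Functions on $\Lambda$ are extended by 0, and $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $\ell^2$. Let $P\mu(x)=k^{-1}\sum_{z\in\NN}\mu(x+z)$, let $P_\Lambda$ be the restriction of the symmetric matrix $P$ to $\Lambda$, and put
$$
G_\Lambda=(I-P_\Lambda)^{-1},\qquad p^\Lambda_t=\exp(Dt(P_\Lambda-I)).
$$
As $\Lambda\uparrow\ZZ^d$ these increase entrywise to $G$ and $p_t$, where $G(x,x)=1/(1-\rho)$ and $p_t(x,y)\le Ct^{-d/2}$. If $u_S=1_S/|S|$, then since $d\ge3$,
\begin{equation}\label{energy}
\int_0^\infty\|p^\Lambda_tu_S\|^2\,dt\le\int_0^\infty\min\{|S|^{-1},Ct^{-d/2}\}\,dt\le C|S|^{-1/3}.
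\end{equation}

\subsection{Putting weights on the 1's}

Run the truncated process $\xi^{S,\Lambda}_t$ with rates $g_0,g_1$. Define weights $\mu_t(x)\ge0$, starting from $\mu_0=u_S$, by three rules.

\begin{itemize}
\item A site in state 0 has weight 0. In particular, a site loses its weight when it switches to 0.
\item When $x$ switches to 1, it is given weight $D\,P\mu_{t-}(x)/g_0(f_x)$. The other weights do not change.
\item Between switches, the weight of a site in state 1 follows
$$
\frac{d}{dt}\mu_t(x)=D\,(P\mu_t(x)-\mu_t(x))+g_1(f_x)\mu_t(x).
$$
\end{itemize}

If there are $j$ switches by time $t$, then all weights up to that time are at most $C^{j+t}$. The number of switches is dominated by a Poisson variable, so all moments are finite.

The rules are designed so that the drift of $\mu_t(x)$ is $D(P\mu_t(x)-\mu_t(x))$ at every $x\in\Lambda$. At a 1, the last term of the differential equation compensates for the possible loss of the weight. At a 0, the rate times the size of the jump is $DP\mu_t(x)$, and if $f_x=0$ there is no jump and $P\mu_t(x)=0$. Thus
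$$
d\mu_t=D(P_\Lambda-I)\mu_t\,dt+dZ_t,
$$
where the $Z_t(x)$ are martingales. They are orthogonal, because two weights never jump together, and $d\langle Z(x)\rangle_t=V_t(x)\,dt$ with
$$
V_t(x)=\begin{cases}
D^2(P\mu_t(x))^2/g_0(f_x)&\hbox{if $x$ is in state 0},\\
g_1(f_x)\mu_t(x)^2&\hbox{if $x$ is in state 1}.
\end{cases}
$$
Here $0/0=0$. Let $v_t(x)=\E V_t(x)$. Solving the linear equation gives $\mu_t=p^\Lambda_tu_S+\int_0^tp^\Lambda_{t-s}\,dZ_s$. Therefore $\E\mu_t=p_t^\Lambda u_S$, and for any function $w$,
\begin{equation}\label{var}
\var\langle w,\mu_t\rangle=\int_0^t\sum_{z\in\Lambda}v_s(z)\,\langle w,p^\Lambda_{t-s}1_z\rangle^2\,ds.
\end{equation}
It follows that for any nonnegative quadratic form $Q$,
\begin{equation}\label{quad}
\E Q(\mu_t)=Q(p^\Lambda_tu_S)+\int_0^t\sum_{z\in\Lambda}v_s(z)\,Q(p^\Lambda_{t-s}1_z)\,ds.
\end{equation}

\subsection{Bounding the noise}

By (i) and (ii) there are supporting lines with nonnegative coefficients,
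\begin{equation}\label{tangent}
f/g_0(f)\le a_0+b_0f,\qquad g_1(f)\le b_1+a_1f,
\end{equation}
with equality at $f=\rho$ in the first and at $f=1-\rho$ in the second. Let $a=D^2a_0+a_1$, and for $\mu$ supported in $\Lambda$ define
\begin{align*}
\Gamma_x(\mu)&=k^{-1}\sum_{z\in\NN}(\mu(x+z)-\mu(x))^2,\\
R_x(\mu)&=\tfrac12a\,\Gamma_x(\mu)+D^2b_0\,(P\mu(x)-\rho\mu(x))^2+b_1\mu(x)^2,\\
R(\mu)&=a\,\langle\mu,(I-P_\Lambda)\mu\rangle+D^2b_0\,\|(P_\Lambda-\rho I)\mu\|^2+b_1\|\mu\|^2.
\end{align*}
These quadratic forms do not involve the configuration. Since $\frac12\sum_{x\in\ZZ^d}\Gamma_x(\mu)=\langle\mu,(I-P_\Lambda)\mu\rangle$, we have
\begin{equation}\label{sumR}
\sum_{x\in\Lambda}R_x(\mu)\le R(\mu)\le C\|\mu\|^2.
\end{equation}

\begin{lemma}\label{noise}
We have $\sum_{x\in\Lambda}V_t(x)\le R(\mu_t)$. For the $q$-voter model we also have $V_t(x)\le R_x(\mu_t)$ for each $x\in\Lambda$.
\end{lemma}

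\begin{proof}
Drop the subscript $t$, and write $\xi$ for the current state. If $x\notin\xi$, only a proportion $f_x$ of its neighbors can have nonzero weight, so Cauchy--Schwarz gives $(P\mu(x))^2\le f_xP(\mu^2)(x)$. Using \eqref{tangent} and $\mu(x)=0$,
\begin{equation}\label{V0}
V(x)\le D^2a_0\,P(\mu^2)(x)+D^2b_0\,(P\mu(x)-\rho\mu(x))^2.
\end{equation}
If $x\in\xi$, then
\begin{equation}\label{V1}
V(x)\le a_1f_x\,\mu(x)^2+b_1\mu(x)^2.
\end{equation}
Summing over the edges that join a 1 to a 0,
$$
\sum_{x\in\ZZ^d\setminus\xi}P(\mu^2)(x)=\sum_{x\in\xi}f_x\,\mu(x)^2\le\frac12\sum_{x\in\ZZ^d}\Gamma_x(\mu),
$$
and the first claim follows.

For the $q$-voter model, $a_0=q\rho^{1-q}$, $a_1=q(1-\rho)^{q-1}$, and $D^2=(\rho(1-\rho))^{q-1}$. Hence $D^2a_0=a_1=a/2$. The second claim follows, since $P(\mu^2)(x)=\Gamma_x(\mu)$ in \eqref{V0} and $f_x\mu(x)^2\le\Gamma_x(\mu)$ in \eqref{V1}.
\end{proof}

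\subsection{Summing over time}

\begin{lemma}\label{green}
For all $x,z\in\Lambda$,
$$
\int_0^\infty R(p^\Lambda_t1_z)\,dt\le\theta\qquad\hbox{and}\qquad
\int_0^\infty\sum_{y\in\Lambda}R_x(p^\Lambda_t1_y)\,dt\le\theta.
$$
\end{lemma}

\begin{proof}
Since $\int_0^\infty(p^\Lambda_t)^2dt=G_\Lambda/2D$, the first integral is the $(z,z)$ entry of
\begin{equation}\label{matrix}
\frac1{2D}\left[aI+D^2b_0(P_\Lambda-\rho I)^2G_\Lambda+b_1G_\Lambda\right].
\end{equation}
Now
$$
(P_\Lambda-\rho I)^2G_\Lambda=(1-\rho)^2G_\Lambda-2(1-\rho)I+I-P_\Lambda.
$$
The diagonal entries of this matrix are at most $\rho$, because $G_\Lambda(z,z)\le1/(1-\rho)$ and $P(z,z)=0$. So by the cases of equality in \eqref{tangent}, and then \eqref{Dtheta}, the first integral is at most
$$
\frac1{2D}\left[D^2(a_0+b_0\rho)+a_1+\frac{b_1}{1-\rho}\right]
=\frac1{2D}\left[\frac{D^2\rho}{g_0(\rho)}+\frac{g_1(1-\rho)}{1-\rho}\right]=\theta.
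$$

For the second integral, write the definition of $R_x$ as $R_x(\mu)=\sum_i\langle w_i,\mu\rangle^2$, with finitely supported functions $w_i$ on $\ZZ^d$. The integral equals $\sum_i\langle w_i,G_\Lambda w_i\rangle/2D$. The quantity $\langle w,G_\Lambda w\rangle$ is the supremum of $2\langle w,\mu\rangle-\langle\mu,(I-P)\mu\rangle$ over real functions $\mu$ supported in $\Lambda$, so it increases to $\langle w,Gw\rangle$ as $\Lambda\uparrow\ZZ^d$. With $G$ in place of $G_\Lambda$, the terms coming from $\frac12\Gamma_x$ add up to $(G-PG)(x,x)=1$. The other two squares give $((P-\rho I)^2G)(x,x)=\rho$ and $G(x,x)=1/(1-\rho)$. The total is again $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{test}]
Let $I_T=\int_0^T\sum_xv_t(x)\,dt$, which is finite. Combining Lemma \ref{noise}, \eqref{quad} with $Q=R$, \eqref{energy}, \eqref{sumR}, and Lemma \ref{green} gives
$$
I_T\le C|S|^{-1/3}+\theta I_T.
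$$
Since $\theta<1$, we get $I_\infty\le C|S|^{-1/3}$. By \eqref{var}, for every $B\subset\Lambda$ and every $t$,
\begin{equation}\label{total}
\var\langle1_B,\mu_t\rangle\le I_\infty\le C|S|^{-1/3}.
\end{equation}
The total weight has mean $m=\langle1_\Lambda,p^\Lambda_tu_S\rangle$, and it vanishes if there are no 1's. Hence $\P(\xi^{S,\Lambda}_t\ne\emptyset)\ge m^2/(m^2+C|S|^{-1/3})$. Let $\Lambda\uparrow\ZZ^d$ with $t$ fixed. Then $m\to1$, and the probability that the untruncated process leaves $\Lambda$ by time $t$ tends to 0. Finally, let $t\to\infty$.
\end{proof}

\subsection{Localizing the estimate}\label{ss:local}

From here to the end of Section \ref{sec:torus} we consider the $q$-voter model with $0<q<1$ and $d\ge3$. By Theorem \ref{return},
$$
\theta=\left(\frac{\rho}{1-\rho}\right)^{(1-q)/2}<1.
$$

\begin{lemma}\label{local}
For nonempty $S,B\subset\Lambda$ and $t>0$,
$$
\var\langle u_B,\mu_t\rangle\le Ct^{-d}\left(|S|^{-1/3}+|B|^{-1/3}\right).
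$$
\end{lemma}

\begin{proof}
For $x,z\in\Lambda$ let
$$
A_s(x)=R_x(p^\Lambda_su_S),\qquad K_s(z,x)=R_x(p^\Lambda_s1_z),\qquad W_s(z)=(p^\Lambda_su_B(z))^2.
$$
Each of these is at most $Cs^{-d}$. By \eqref{energy}, \eqref{sumR}, and Lemma \ref{green},
\begin{align}
\int_0^\infty\sum_xA_s(x)\,ds&\le C|S|^{-1/3},&\int_0^\infty\sum_xK_s(z,x)\,ds&\le\theta,\label{fwd}\\
\int_0^\infty\sum_zW_s(z)\,ds&\le C|B|^{-1/3},&\int_0^\infty\sum_zK_s(z,x)\,ds&\le\theta.\label{bwd}
\end{align}
The second part of Lemma \ref{noise} and \eqref{quad} give
$$
v_t(x)\le A_t(x)+\int_0^t\sum_zv_s(z)K_{t-s}(z,x)\,ds.
$$
We iterate this inequality. After $j$ steps the remainder has $L^1$ norm at most $\theta^jI_\infty$, which tends to 0. So by \eqref{var}, the variance is at most
$$
\sum_{j\ge0}\ \int_{s_0+\dots+s_{j+1}=t}\ \sum_{z_0,\dots,z_j}
A_{s_0}(z_0)K_{s_1}(z_0,z_1)\cdots K_{s_j}(z_{j-1},z_j)W_{s_{j+1}}(z_j).
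$$
In the $j$th term, some $s_i$ is at least $t/(j+2)$. Bound the corresponding factor by $C(j+2)^dt^{-d}$, and integrate the other $j+1$ times over $[0,\infty)$. The factors to its left and those to its right have no variable in common. Bound the former by \eqref{fwd} and the latter by \eqref{bwd}, in each case starting next to the removed factor. At least one of $A$ and $W$ is present, along with at least $j-1$ copies of $K$. Summing over $i$, the $j$th term is at most
$$
C(j+2)^{d+1}\theta^{j-1}t^{-d}\left(|S|^{-1/3}+|B|^{-1/3}\right),
$$
and this is summable in $j$.
\end{proof}

\begin{lemma}\label{hit}
For finite nonempty $S,B\subset\ZZ^d$,
$$
\limsup_{t\to\infty}\ \sup_{\xi\supset S}\P_\xi(\xi_t\cap B=\emptyset)\le C\left(|S|^{-1/3}+|B|^{-1/3}\right).
$$
\end{lemma}

\begin{proof}
By \eqref{mono}, $\xi_t\cap B=\emptyset$ forces $\langle u_B,\mu_t\rangle=0$. Apply Chebyshev's inequality and Lemma \ref{local}, and let $\Lambda\uparrow\ZZ^d$. The mean becomes $\langle u_B,p_tu_S\rangle$. By the local central limit theorem, this is asymptotic to $ct^{-d/2}$, with $c>0$ independent of $S$ and $B$.
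\end{proof}

By symmetry, Lemma \ref{hit} also holds with the opinions interchanged.

\section{Convergence to equilibrium}\label{sec:cct}

In this section we prove Theorem \ref{cct}. The idea is that a surviving dual eventually becomes large, and the product of the spins over a large set is nearly a fair coin.

\subsection{Randomizing the parity}

Let $B_r(x)$ be the set of sites that can be reached from $x$ in at most $r$ steps from $\NN$. Given $r\ge1$, call $x$ \emph{mixed} if both opinions occur in $B_r(x)$.

\begin{lemma}\label{parity}
There is a $c_r>0$ so that if at least $m$ points of the finite set $A$ are mixed in $\xi$, then $|\psi^\xi_1(A)|\le e^{-c_rm}$.
\end{lemma}

\begin{proof}
Select at least $m/|B_{2r}(0)|$ mixed points of $A$ whose balls $B_r(x)$ are disjoint. For each of them, take a shortest path $x=y_0,y_1,\dots,y_s$ to a site with the other opinion. Use the construction of Section \ref{ss:dual}, and let $F_x$ be the event that the only updates in $B_r(x)\times[0,1]$ are the following.
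\begin{itemize}
\item During $[0,1/2]$, $y_i$ copies $y_{i+1}$ for $i=s-1,\dots,1$, in that order.
\item During $(1/2,1]$ there is either no update, or a single \emph{optional} one in which $x$ copies $y_1$.
\end{itemize}
The $F_x$ are independent, and their probabilities are bounded below in terms of $r$. Condition on which of them occur, and on all updates except the optional ones belonging to those that occur. The optional updates are then present independently, with a fixed probability $p\in(0,1)$. Each reverses $\sigma_1(x)$. It affects no other site, because no neighbor of $x$ is updated after time 1/2. So if $X$ is the number of $F_x$ that occur, $|\psi_1^\xi(A)|\le\E|1-2p|^X\le e^{-c_rm}$.
\end{proof}

Let $h(A)=\P(\zeta^A_t=\emptyset\hbox{ for some }t)$.

\begin{lemma}\label{unif}
For each $\eta>0$ there are $M$ and $m$ with the following property. Let $S_0,S_1$ be disjoint sets with $M$ points each, and let $\Omega$ be the set of configurations equal to $i$ on $S_i$ for $i=0,1$. Then
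\begin{itemize}
\item[(a)] $\beta_0+\beta_1\le\eta$ for every initial configuration in $\Omega$;
\item[(b)] $\limsup_{t\to\infty}\sup_{\xi\in\Omega}|\psi^\xi_t(A)|\le\eta$ for every finite $A$ with $|A|\ge m$;
\item[(c)] $\limsup_{t\to\infty}\sup_{\xi\in\Omega}|\psi^\xi_t(A)-h(A)|\le\eta$ for every finite $A$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{hit} we can choose $M$ and $r$ so that for every $x$,
$$
\limsup_{t\to\infty}\ \sup_{\xi\in\Omega}\P_\xi(x\hbox{ is not mixed in }\xi_t)\le\eta/4.
$$
This gives (a). By Markov's inequality, at least half of the points of $A$ are mixed in $\xi_t$, except with probability $\eta/2+o(1)$. The Markov property and Lemma \ref{parity} now give
$$
|\psi^\xi_{t+1}(A)|\le\eta/2+o(1)+e^{-c_r|A|/2}
$$
uniformly on $\Omega$. This proves (b).

For (c), let $\tau$ be the first time that $\zeta^A_t$ is empty or has at least $m$ points. We claim that $\tau<\infty$ a.s. Fix $z\in\NN$. From any nonempty state, a particle $x$ that maximizes $x\cdot z$ can take a bounded number of steps $z$, after which it has no occupied neighbor. It can then branch with $|H|=2$, which adds two particles. Before $\tau$ the total jump rate is at most $2m$, so the probability of reaching size $m$ in this way within one unit of time is bounded below. This proves the claim. By \eqref{dual} and the strong Markov property of the dual,
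$$
\left|\psi^\xi_t(A)-\E\left[\psi^\xi_{t-\tau}(\zeta^A_\tau);\tau\le t\right]\right|\le\P(\tau>t).
$$
Since $\psi_t^\xi(\emptyset)=1$, (b) and Fatou's lemma give
\begin{equation}\label{stopped}
\limsup_{t\to\infty}\ \sup_{\xi\in\Omega}\left|\psi^\xi_t(A)-\P(\zeta^A_\tau=\emptyset)\right|\le\eta.
\end{equation}
This remains true if $m$ is increased in the definition of $\tau$. As $m\to\infty$, $\P(\zeta^A_\tau=\emptyset)\uparrow h(A)$, and (c) follows.
\end{proof}

\subsection{Identifying the limit}

\begin{proof}[Proof of Theorem \ref{cct}]
Start from product measure with density 1/2. By \eqref{dual},
$$
\E\prod_{x\in A}\sigma_t(x)=\P(\zeta^A_t=\emptyset)\to h(A).
$$
So the process converges in distribution to a measure $\nu$ with correlations $h(A)$. This limit is stationary, translation invariant, and symmetric in the two opinions. The initial state contains arbitrarily large sets $S$, so Lemma \ref{hit} gives $\nu(\xi\cap B=\emptyset)\le C|B|^{-1/3}$ for all finite $B$. Thus under $\nu$ there are infinitely many 1's, and by symmetry infinitely many 0's.

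Next we prove mixing. By (b) and (c), $h(A)\le2\eta$ when $|A|\ge m$. Given $A$ and $A'$, choose $t$ so that each of the two duals has, with probability at least $1-\eta$, died out or reached size $m$ by time $t$. With probability tending to 1 as $|x|\to\infty$, the dual from $A\cup(x+A')$ is, up to time $t$, a disjoint union of two independent duals. Hence $h(A\cup(x+A'))$ and $h(A)h(A')$ both equal
$$
\P(\zeta^A_t=\emptyset)\,\P(\zeta^{A'}_t=\emptyset)+O(\eta)+o(1).
$$
Since $\eta$ is arbitrary, $\nu$ is mixing.

If $\xi_0$ has infinitely many sites of each opinion, then (a) and (c) apply for every $\eta$, so $\beta_0=\beta_1=0$ and $\xi_t\Rightarrow\nu$. By symmetry, the only other case to consider is that of a finite nonempty $\xi_0$, for which $\beta_1=0$. Let $T$ be the first time that $|\xi_t|=0$ or $|\xi_t|\ge M$, and let $\beta=\P(\xi_T=\emptyset)$. Before $T$, the number of 1's increases at rate at least $1/k$ and decreases at rate at most $M$. So $T<\infty$ a.s.\ and $\beta<1$. Applying Lemma \ref{unif} at time $T$ gives $\beta\le\beta_0\le\beta+\eta(1-\beta)$ and
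$$
\limsup_{t\to\infty}\left|\psi_t^{\xi_0}(A)-(-1)^{|A|}\beta-(1-\beta)h(A)\right|\le\eta.
$$
Taking $\eta<1$ shows that $\beta_0<1$, and letting $\eta\to0$ completes the proof.
\end{proof}

\section{Exponential persistence}\label{sec:torus}

In this section we prove Theorem \ref{torus}. We show that for an exponentially long time most blocks contain both opinions, and then use Lemma \ref{unif} to find the density.

\subsection{Block construction}

Fix a large integer $\ell$, and let $L$ be much larger. Cut each coordinate circle into the same even number of intervals, with lengths in $[\ell,2\ell]$. This divides $\TT_n$ into $N$ blocks, where $n/(2\ell)^d\le N\le n/\ell^d$. A grid with even sides has a Hamiltonian cycle, so we can list the blocks as $Q_i$, $i\in\ZZ/N\ZZ$, with consecutive blocks sharing a face. Reducing to one dimension along a long path is a device used by Mountford \cite{M} for the contact process. Let $\Lambda_i$ be the set of sites within sup-norm distance $4\ell$ of $Q_i$. The process truncated to $\Lambda_i$ is the same on $\TT_n$ as on $\ZZ^d$.

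\begin{lemma}\label{block}
If $S\subset Q_i\cup Q_{i+1}$ and $|S|=\ell$, then
$$
\P\left(|\xi^{S,\Lambda_i}_{\ell^2}\cap Q_i|<\ell\right)\le C\ell^{-1/3}.
$$
\end{lemma}

\begin{proof}
Let $t=\ell^2$, $X=\sum_{x\in Q_i}\mu_t(x)$, and $X'=\sum_{x\in Q_i}\mu_t(x)^2$. The mean of $X$ is the probability that a rate $D$ random walk, started uniformly on $S$, stays in $\Lambda_i$ and is in $Q_i$ at time $\ell^2$. By Donsker's theorem this is at least some $c_0>0$ for all large $\ell$. By \eqref{total}, $\P(X<c_0/2)\le C\ell^{-1/3}$.

Lemma \ref{local} with $B=\{x\}$ gives $\E\mu_t(x)^2\le Ct^{-d}$, so $\E X'\le C\ell^{-d}$. If $Q_i$ contains fewer than $\ell$ sites in state 1, then $X^2\le\ell X'$ by Cauchy--Schwarz. Since $\P(\ell X'\ge c_0^2/4)\le C\ell^{1-d}$, the result follows.
\end{proof}

Use the construction of Section \ref{ss:mono}. Call $(i,j)$ \emph{bad} if $|\xi_{j\ell^2}\cap Q_i|<\ell$. Call $(i,0)$ \emph{closed} if it is bad. For $j\ge1$, if $Q_i\cup Q_{i+1}$ contains at least $\ell$ sites in state 1 at time $(j-1)\ell^2$, choose $\ell$ of them by a fixed rule, and run the process truncated to $\Lambda_i$ from this set for time $\ell^2$. Call $(i,j)$ closed if this is done and the event in Lemma \ref{block} occurs. By \eqref{mono},
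\begin{equation}\label{stav}
\hbox{if $(i,j)$ is bad and not closed, then $(i,j-1)$ and $(i+1,j-1)$ are bad.}
\end{equation}
Each $\Lambda_i$ meets a bounded number of the others, and given the past, trials in disjoint $\Lambda_i$ are independent. The points $(i,0)$ are closed independently, with probability tending to 0 as $\ell\to\infty$. Conditioning one level at a time, we find an $\ep=\ep(\ell)$, tending to 0 as $\ell\to\infty$, so that
\begin{equation}\label{closed}
\P(\hbox{all points of $F$ are closed})\le\ep^{|F|}\quad\hbox{for every finite $F$.}
\end{equation}

\subsection{Counting contours}

The next proof is the contour argument for oriented percolation (see \cite{D84}), adapted to a cylinder.

\begin{lemma}\label{contour}
Suppose $24\ep^{1/3}\le1/2$ and $N(j+2)\le2^N$. For every nonempty $I\subset\ZZ/N\ZZ$,
$$
\P(\hbox{all points of $I\times\{j\}$ are bad})\le2(24^3\ep)^{|I|}.
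$$
\end{lemma}

\begin{proof}
Suppose the event occurs. Let $\mathcal W$ be the smallest set that contains $I\times\{j\}$, and contains $(i,s-1)$ and $(i+1,s-1)$ whenever it contains a point $(i,s)$ that is not closed. By \eqref{stav}, all of its points are bad, and they lie in levels $0,\dots,j$.

On the cylinder $(\RR/N\ZZ)\times\RR$, draw for each $(i,s)\in\mathcal W$ the directed triangle that starts at $(i+s/2,s)$ and takes the steps
$$
(1,0),\qquad(-1/2,1),\qquad(-1/2,-1).
$$
These triangles share no edges. If $(i,s)$ is not closed, then its base, the left side of the triangle of $(i+1,s-1)$, and the right side of the triangle of $(i,s-1)$ form another directed triangle, which points downward. Delete all of these downward triangles, which also share no edges. The remaining edges can be split into edge-disjoint directed circuits, and their total horizontal displacement is 0. Every remaining horizontal edge is the base of a closed point. The $2|I|$ slanted edges of the top triangles all remain.

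Keep the circuits that pass through the apex of a top triangle, and those with nonzero horizontal displacement. The latter wind around the cylinder, so each has at least $N$ edges. The circuits kept still have total horizontal displacement 0. So if they have $m$ edges, exactly $m/3$ of these are horizontal, and $m\ge3|I|$.

We now count the possible families. Start each circuit that meets a top apex at such an apex, list these circuits in the order of their starting points, and put the others after them. There are at most $3^m$ sequences of steps, $2^m$ ways to cut the sequence into circuits, and $2^{|I|}\le2^m$ sets of starting apexes. There are at most $m/N$ other circuits, each with at most $N(j+2)\le2^N$ possible starting points, which gives another factor $2^m$. By \eqref{closed}, the probability is at most $\sum_{m\ge3|I|}24^m\ep^{m/3}$.
\end{proof}

\subsection{Controlling the density}

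\begin{proof}[Proof of Theorem \ref{torus}]
Let $\eta=\gamma/2^{d+2}$. Call a configuration \emph{balanced} if all but at most $2\eta N$ blocks contain at least $\ell$ sites of each opinion. Take $M$ from Lemma \ref{unif}. Sum Lemma \ref{contour} over the at most $2^N$ sets with $|I|\ge\eta N$, and do the same with the opinions interchanged. This shows that we can fix $\ell\ge M$ so that for large $n$,
\begin{equation}\label{balanced}
\P(\xi_{j\ell^2}\hbox{ is not balanced})\le e^{-N}\quad\hbox{for all $j\le2^{N/2}$.}
\end{equation}

\medskip\noindent
{\bf Step 1. The mean.} The dual preserves parity, so $h(\{0\})=0$. Apply Lemma \ref{unif}(c) to the finitely many pairs $S_0,S_1\subset[-2\ell,2\ell]^d$. This gives a $T_0$ so that on $\ZZ^d$, $|\E_\xi\sigma_t(x)|\le2\eta$ whenever $t\ge T_0$ and $x+[-2\ell,2\ell]^d$ contains at least $M$ sites of each opinion.

Let $T_1=T_0+\ell^2$. The probability that the dual from $x$ travels distance $L/4$ by time $T_1$ tends to 0. So for large $n$ the same bound, with $3\eta$, holds on $\TT_n$ for $t\in[T_0,T_1]$. The exceptional blocks of a balanced configuration cover at most $2^{d+1}\eta n$ sites. Therefore
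$$
|\E_\xi U_n(t)-1/2|\le2^{d+1}\eta\quad\hbox{if $\xi$ is balanced and $t\in[T_0,T_1]$.}
$$

\medskip\noindent
{\bf Step 2. Concentration.} Let $\Phi_s(\xi)=\E_\xi|\xi_s|$. By \eqref{dual}, changing $\xi$ at one site $z$ changes $\Phi_s(\xi)$ by at most
$$
\sum_x\P(z\in\zeta_s^{\{x\}})=\E|\zeta_s^{\{0\}}|\le e^{2ks}.
$$
So for $t\le T_1$, the martingale $\Phi_{t-s}(\xi_s)$, $0\le s\le t$, has jumps of size at most $K=e^{2kT_1}$, at total rate at most $n$. Its exponential martingale gives
$$
\E_\xi\exp\big(\lambda(|\xi_t|-\Phi_t(\xi))\big)\le\exp(nT_1K^2\lambda^2)\quad\hbox{for $|\lambda|\le1/K$.}
$$
Hence $\P_\xi(|U_n(t)-\E_\xi U_n(t)|>\eta)\le2e^{-c_1n}$ for some $c_1>0$.

\medskip\noindent
{\bf Step 3. All times.} Any $t\in[T_0,2^{N/2}]$ can be written as $j\ell^2+t'$ with $t'\in[T_0,T_1]$. By \eqref{balanced}, the Markov property, and the first two steps,
$$
\P\left(|U_n(t)-1/2|>(2^{d+1}+1)\eta\right)\le e^{-N}+2e^{-c_1n}.
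$$
The number of switches in a time interval of length $\eta$ is dominated by a Poisson variable with mean $\eta n$, so it exceeds $2\eta n$ with exponentially small probability. Take a union bound over the times $T_0+i\eta\le e^{cn}$, with $c$ small. Since $(2^{d+1}+3)\eta\le\gamma$, the first assertion follows.

\medskip\noindent
{\bf Step 4. Consensus.} Use the construction of Section \ref{ss:dual}, and measure distance from the origin in steps from $\NN$. Suppose that for each $r\ge1$, during $[r-1,r]$ no site at distance $r-1$ is updated, while each site at distance $r$ is updated exactly once and copies a neighbor at distance $r-1$. By induction, all sites within distance $r$ agree at time $r$, so there is consensus by time $n$. Each site is constrained during at most two unit intervals, so this event has probability at least $e^{-C'n}$, whatever the initial state. Repeating the trial gives the second assertion.
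\end{proof}

\section{Bounding the return probability}\label{sec:return}

It remains to prove Theorem \ref{return}. Note that $k$ is even and at least $2d$. If $k=6$, then $d=3$ and $\NN$ consists of a basis of $\ZZ^3$ and its negatives. The walk is then a linear image of simple random walk, for which $\rho=0.3405\ldots$, see \cite{W}. So suppose $k\ge8$.

Let $\omega$ be uniform on $(\RR/2\pi\ZZ)^d$, and put
$$
Y=Y(\omega)=\sum_{z\in\NN}(1-\cos(z\cdot\omega)),\qquad F(y)=\P(Y<y).
$$
Then $\E Y=\var Y=k$, and Fourier inversion gives $1/(1-\rho)=k\,\E(1/Y)<\infty$. We must show that $\E(1/Y)<2/k$. Small values of $Y$ are controlled by adding a level set to itself, an idea that goes back to Hal\'asz \cite{Ha}.

\begin{lemma}\label{double}
If $0<y\le2$, then $F(4y)\ge8F(y)$.
\end{lemma}

\begin{proof}
Choose linearly independent $z_1,z_2,z_3\in\NN$, and a linear map $T:\RR^3\to\RR^d$ with $z_i\cdot Tw=w_i$. Let $\mathcal K$ be the compact group of all $\omega$ with $z_i\cdot\omega\in2\pi\ZZ$ for $i=1,2,3$. If $w$ is uniform on $(-\pi,\pi)^3$ and $\kappa$ is an independent Haar distributed element of $\mathcal K$, then $Tw+\kappa$ is uniform on $(\RR/2\pi\ZZ)^d$. Indeed, $\E e^{iz\cdot\kappa}=0$ unless $z$ is an integer combination of the $z_i$, and in that case $\E e^{iz\cdot Tw}=0$ unless $z=0$.

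Let $\mathcal K(w,y)=\{\kappa\in\mathcal K:Y(Tw+\kappa)<y\}$. Since $Y(Tw+\kappa)\ge2(1-\cos w_i)$ and $y\le2$, this set is empty unless $w\in(-\pi/2,\pi/2)^3$. The formula $Y=\frac12\sum_{z\in\NN}|1-e^{iz\cdot\omega}|^2$ shows that $\sqrt Y$ is subadditive, so
$$
\mathcal K(w,y)+\mathcal K(w,y)\subset\mathcal K(2w,4y).
$$
Thus the Haar measure of $\mathcal K(2w,4y)$ is at least that of $\mathcal K(w,y)$. Integrate over $w\in(-\pi/2,\pi/2)^3$. The change of variables $w\mapsto2w$ gives the factor 8.
\end{proof}

\begin{proof}[Proof of Theorem \ref{return}]
We have $\E(1/Y)=\int_0^\infty F(y)y^{-2}\,dy$. By Lemma \ref{double},
$$
\int_0^2\frac{F(y)}{y^2}\,dy\le\frac12\int_0^8\frac{F(y)}{y^2}\,dy,
\quad\hbox{and hence}\quad
\int_0^2\frac{F(y)}{y^2}\,dy\le\int_2^8\frac{F(y)}{y^2}\,dy.
$$
It follows that $\E(1/Y)\le\E\chi(\max\{Y,2\})$, where $\chi(y)=1/y+(1/y-1/8)^+$.

We will bound this by a quadratic. Let $b=k+1\ge9$ and
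$$
\Pi(y)=\frac2b-\frac y{b^2}+\frac{(y-b)^2}{b(b-1)},
\quad\hbox{so that}\quad
\Pi(y)-\frac1y=\left(1-\frac yb\right)^2\left(\frac b{b-1}-\frac1y\right).
$$
The last expression is nonnegative for $y\ge2$. At $y=2$ it equals
$$
\frac12\left(1-\frac2b\right)\left(1-\frac2{b(b-1)}\right)\ge\frac{245}{648}>\frac38.
$$
For $2\le y\le8$ we have $(b-y)/(b-2)\ge(9-y)/7$, and $b/(b-1)-1/y$ is increasing in $y$. So on this interval
$$
\Pi(y)-\frac1y\ge\frac38\left(\frac{9-y}7\right)^2\ge\frac1y-\frac18,
$$
where the second inequality holds because
$$
3y(9-y)^2-49(8-y)=(y-2)\left(3(y-8)^2+4\right)\ge0.
$$
Thus $\Pi\ge\chi$ on $[2,\infty)$. Since $\Pi$ is decreasing on $[0,2]$, we have $\Pi(y)\ge\chi(\max\{y,2\})$ for all $y\ge0$. Finally, $\E(Y-b)^2=b$, so
$$
\E(1/Y)\le\E\,\Pi(Y)=\frac1b+\frac1{b^2}+\frac1{b-1}<\frac2{b-1}=\frac2k.\qedhere
$$
\end{proof}

\end{document}
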